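\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{booktabs,times,mathtools,amssymb,amsthm,enumitem}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\List}{\mathcal{L}}
\newcommand{\Khat}{\widehat K}
\newcommand{\qg}{q_{\mathrm{gen}}}
\newcommand{\qh}{q_{\mathrm{hom}}}
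\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\capp}{Cap}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\title{Quasi-Polynomial TDS Learning of Halfspace Intersections,\\ with Matching SQ Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Klivans, Stavropoulos, and Vasilyan showed that $\eps$-balanced intersections of $k$ homogeneous halfspaces in $\R^d$ admit \emph{testable learning with distribution shift} (TDS learning) under Gaussian training data in time $\poly(d)2^{\poly(k/\eps)}$. Later algorithms handle general halfspaces but remain exponential in $k$.

We give a proper TDS learner for $\eps$-balanced intersections of $k$ general halfspaces with running time $(dk)^{O(\log(k/\eps))}$. We also prove statistical query lower bounds that rule out fully polynomial time, even for homogeneous halfspaces and constant $\eps$. For $k/\eps\le d$ and $k\le 2^{(\log d)^{0.99}}$, our upper and lower bounds agree up to a constant factor in the exponent of $d$. The exponent is $1+\log(k/\eps)/\log\log d$ for general halfspaces. For homogeneous halfspaces it is the smaller of this and $1+\sqrt{k\log(k/\eps)/\log d}$. For larger $k$, a factor of $\log\log d$ in the exponent remains open.

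The main tool finds the normals of a polytope by evaluating the gradient of its smoothed indicator at random points. It also gives a proper PAC learner for arbitrary intersections of $k$ halfspaces under the Gaussian that runs in time $\poly(d)(k/\eps)^{O(\log k)}$.
\end{abstract}

\section{Introduction}

A classifier trained on one distribution is often used on another. The classical theory of domain adaptation bounds the resulting error by a discrepancy between the two distributions \cite{BBCP06,MMR09}, but offers no efficient way to evaluate that discrepancy. TDS learning, introduced in \cite{KSV24b}, makes the certificate part of the algorithmic task. The learner sees labeled training examples and unlabeled examples from an arbitrary test distribution. It may reject, although not when the two marginals coincide. If it accepts, its hypothesis must be accurate on the test distribution.

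Intersections of $k$ halfspaces under Gaussian training data are a central example for this model. Klivans, Stavropoulos, and Vasilyan \cite{KSV24a} obtained the running time $\poly(d)2^{\poly(k/\eps)}$ for homogeneous halfspaces, assuming that both labels have probability at least $\eps$. This balance assumption cannot be dropped: without it, two halfspaces already have statistical query (SQ) complexity $d^{\Omega(1/\eps^2)}$ \cite{DIKM26}. With it, the known algorithms are exponential in $k$, while the known lower bound does not grow with $k$ and does not apply to homogeneous halfspaces.

\subsection{Our Results}

We reduce the dependence on $k$ from exponential to quasi-polynomial and show that it cannot be made polynomial in the SQ model. Our learners are proper and need no non-degeneracy assumption. They have an integer parameter $p$ that trades the cost of testing against the cost of training. The running times are
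\[
 \underbrace{d^{O(p)}\,k^{O(k)}\,(1/\eps)^{O(k/p)}}_{\text{homogeneous, }p\le k\text{ (Theorem \ref{thm:hom})}}
 \qquad\text{and}\qquad
 \underbrace{d^{O(p)}\,k^{O(p\,(k/\eps)^{1/p})}}_{\text{general (Theorem \ref{thm:gen})}} .
\]
Table \ref{tab:upper} lists some special cases. With the best choice of $p$, these bounds meet our SQ lower bound (Theorem \ref{thm:lower}) in the range given in Table \ref{tab:sq}. For example, for a large fixed number $k$ of homogeneous halfspaces and $\eps=k/d$, the complexity is $d^{\Theta(\sqrt k)}$.

\begin{table}[ht]
\centering\small
\begin{tabular}{clll}
\toprule
 & \textbf{Halfspaces} & \textbf{Run-time} & \textbf{Reference}\\
\midrule
1 & Homogeneous & $\poly(d)2^{\poly(k/\eps)}$ & \cite{KSV24a}\\
2 & Homogeneous & $(dk/\eps)^{O(k)}+d(k/\eps)^{O(k^2)}$ & \cite{KSV24a}\\
3 & Homogeneous & $\poly(d)(k/\eps)^{O(k)}$ & Theorem \ref{thm:hom}, $p=1$\\
4 & Homogeneous & $k^{O(k)}(d/\eps)^{O(\sqrt k)}$ & Theorem \ref{thm:hom}, $p=\lceil\sqrt k\rceil$\\
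\midrule
5 & General & $d^{\poly(k/\eps)}$ (no balance needed) & \cite{KSV24b,KSV26}\\
6 & General & $d^32^{\poly(k/\eps)}+d^{O(\log(k/\eps))}(k/\eps)^{O(k^2)}$ & \cite{KSV24a}\\
7 & General & $\poly(d)2^{\poly(k/\eps)}$ & \cite{CKKSV24}\\
8 & General & $d^{O(1/a)}2^{O_a((k/\eps)^a)}$, any $a\in(0,1]$ & Theorem \ref{thm:gen}, $p=\lceil 2/a\rceil$\\
9 & General & $(dk)^{O(\log(k/\eps))}$ & Theorem \ref{thm:gen}, $p=\lceil\log(k/\eps)\rceil$\\
\bottomrule
\end{tabular}
\caption{TDS learners for $\eps$-balanced intersections of $k$ halfspaces. Row 7 is quoted in coarse form; \cite{CKKSV24} has finer bounds for intersections, which are also exponential in $k$.}
\label{tab:upper}
\end{table}

\begin{table}[ht]
\centering\small
\begin{tabular}{clll}
\toprule
 & \textbf{Halfspaces} & \textbf{Range of $k$} & \textbf{Exponent of $d$ in the SQ complexity}\\
\midrule
1 & General & $k\le 2^{(\log d)^{0.99}}$ & $\Theta(\ell/\log\log d)$\\
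2 & Homogeneous & $k\le 2^{(\log d)^{0.99}}$ & $\Theta(\min\{\ell/\log\log d,\ \sqrt{k\ell/\log d}\,\})$\\
3 & Either & $k> 2^{(\log d)^{0.99}}$ & between $\Omega(\ell/\log\log d)$ and $O(\ell)$\\
\bottomrule
\end{tabular}
\caption{Complexity of TDS learning balanced intersections, where $\ell=\log(k/\eps)$, $k\ge3$, $\eps\le1/100$ and $k/\eps\le d$. The lower bounds apply once the displayed expression exceeds an absolute constant. Below that constant the problem is solvable in time $\poly(d)$.}
\label{tab:sq}
\end{table}

The training phase is of interest without distribution shift. It properly PAC learns every intersection of $k$ halfspaces under the Gaussian in time $\poly(d)(k/\eps)^{O(\log k)}$ (Corollary \ref{cor:pac}). We know of no earlier algorithm for this problem that is quasi-polynomial in $d$, $k$ and $1/\eps$ together.

We do not close the gap in row 3 of Table \ref{tab:sq}, and we do not settle whether PAC learning is possible in fully polynomial time.

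\subsection{Techniques}

\paragraph{Finding Normals from Random Gradients.}
Suppose that a set of Gaussian mass $e^{-O(L)}$ lies in the halfspace $u\cdot x\le O(\sqrt L)$, where $u$ is unknown. Smooth its indicator with Gaussian noise to get a function $F$. The function $\Phi^{-1}(F)$ is $1$-Lipschitz, and the constraint forces it to fall at almost unit rate along $u$ over a distance $O(\sqrt L)$. Wherever it does so, its gradient is almost $-u$. A Gaussian point lands in such a place with probability $e^{-O(L)}$, in any dimension. Since $F$ has a very accurate polynomial approximation of degree $O(L)$, we can learn its gradient and sample a short list of candidates for $u$.

Given an approximation $w$ to a normal $w_i$, we apply this to the positive examples that are extreme in direction $w$. The hidden direction is then that of $w_i-w$, so one of the candidates halves the error. A packing bound for thin caps of a convex set lets us prune the list between rounds.

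\paragraph{Certifying One Halfspace at a Time.}
The learner of \cite{KSV24a} enumerates $k$-tuples of candidate halfspaces. We avoid this in two ways. First, training data can certify that a single candidate is close to a true facet, because the density of positive examples jumps there. This gives the hypothesis and controls its false negatives. Second, our list approximates \emph{every} normal, including those of halfspaces that never affect a training label. The accuracy is proportional to the distance between that halfspace's boundary and the bulk of the positive examples. One threshold test per list element, together with a moment test, then controls the false positives.

\paragraph{Hiding Many Halfspaces in a Cone.}
The lower bound follows the reduction from non-Gaussian component analysis in \cite{KSV24a}, with two changes. We hide $\Theta(k)$ halfspaces at once, so each needs test mass only $\Theta(\eps/k)$. In the homogeneous case we also add a known cone with very little mass near its apex. Inside this cone, the homogeneous constraint $v\cdot z\le Tx_0$ behaves like one with a large threshold.

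\subsection{Related Work}

\paragraph{Intersections of Halfspaces.}
Under the Gaussian, polynomial regression takes time $d^{O(\log k/\eps^2)}$ \cite{KOS08}. Vempala's subspace methods \cite{Vem10a,Vem10b} are exponential in $k$ if one asks for polynomial dependence on $1/\eps$; see \cite{KSV24a} for a gap in the analysis of \cite{Vem10b}. Diakonikolas, Kane, and Stewart \cite{DKS18} reduce the dimension to $O(k)$ in polynomial time, which leads to the bound $\poly(d)(k/\eps)^{O(k^2)}$. Lemma \ref{lem:pca} is in substance their dimension reduction, and we reprove it in the form that we need. Following \cite{APS26}, Patel and Vempala \cite{PV26} learn polyhedra with margin $\rho$ under any distribution in time $\poly(k,1/\eps,1/\rho)\exp(O(\sqrt{d\log(1/\rho)\log k}))$. This is exponential in $\sqrt k$ even when $d$ is replaced by $k$.

\paragraph{Distribution Shift.}
The closest algorithms are those of \cite{KSV24a} and of Chandrasekaran et al.\ \cite{CKKSV24}. The latter also separate training from testing, and they offer features that we do not pursue, such as accepting many non-Gaussian test distributions. Sandwiching polynomials give TDS learners that tolerate label noise and need no balance, at cost $d^{\poly(k/\eps)}$ \cite{KSV24b,KSV26}. For balanced intersections of two general halfspaces, \cite{KSV24a} prove a lower bound of $d^{\Omega(\log(1/\eps)/\log\log(1/\eps))}$ when $d=\eps^{-1/4}$. Our results show that the doubly logarithmic factor there is not an artifact of the proof.

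\paragraph{Reliable Learning.}
Using the fact that all positive examples lie in a halfspace is the theme of reliable learning \cite{DRZ24}. The reliable learner of \cite{DIKM26} for intersections has dimension dependence $d^{O(m)}$ with $m=O(\log(k/\eps))$, multiplied by $\exp(m^{O(m)})$.

\paragraph{Borrowed Tools.}
The Lipschitz property of $\Phi^{-1}(F)$ is due to Bakry and Ledoux \cite{BL96}. Refining a normal near its current boundary is a form of localization \cite{ABL17}. Our packing lemma is in the spirit of economic cap coverings \cite{BL88}. The proof of Lemma \ref{lem:pca} uses an idea from the stability theory of the Poincar\'e inequality \cite{CF20}. Strip tests and moment tests come from \cite{GKSV24,KSV24b}. In the lower bound, the Legendre correction is from \cite{DKS17}, and the degree-by-degree estimate follows \cite{DKRS23}.

\subsection{Preliminaries}

We write $\gamma$ for the standard Gaussian measure, and $\phi,\Phi$ for its density and distribution function on $\R$. Expectations and norms $\|f\|_2$ of functions refer to $\gamma$ unless stated otherwise. Logarithms are natural, $c$ and $C$ denote absolute constants, and running times count real arithmetic operations. We make no attempt to optimize constants. Throughout, $d,k\ge2$, $\eps\le1/2$, and the target is
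\[
K=\{x\in\R^d: w_i\cdot x\le t_i \text{ for all } i\in[k]\},\qquad \|w_i\|=1 .
\]
It is \emph{homogeneous} if all $t_i$ are $0$, and \emph{$\eta$-balanced} if $\eta\le\gamma(K)\le1-\eta$. Let $W$ be the span of the $w_i$. We identify classifiers with their positive regions.

\paragraph{Learning Setup.}
A TDS learner \cite{KSV24b} receives examples $(x,\ind_K(x))$ with $x\sim\gamma$, and unlabeled examples from an arbitrary distribution $\D'$. It either rejects, or accepts and outputs a set $\Khat$. We require:
\begin{enumerate}[label=(\alph*)]
\item (Soundness.) The probability that it accepts and $\D'(\Khat\triangle K)>\eps$ is at most $0.05$.
\item (Completeness.) If $\D'=\gamma$, it accepts with probability at least $0.95$.
\end{enumerate}
It is \emph{proper} if $\Khat$ is an intersection of at most $k$ halfspaces, homogeneous ones when the class is homogeneous. Our upper bounds use only the half $\gamma(K)\ge\eps$ of the balance condition. For $\eta$-balanced targets, run them with $\min\{\eps,\eta\}$.

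\section{Proper TDS Learners for Halfspace Intersections}\label{sec:upper}

\subsection{Retrieving the Normals}

How well the training data determine a normal depends on how many positive examples lie near the corresponding hyperplane. The following quantity measures this.

\begin{definition}[Cap Depth]
Let $\capp_i(r)=K\cap\{x:w_i\cdot x\ge t_i-r\}$. For $0<\delta<\gamma(K)$, let $r_i(\delta)$ be the least $r$ with $\gamma(\capp_i(r))=\delta$.
\end{definition}

The function $r_i$ is nondecreasing. Also $r_i(\delta)\ge\delta$, because a strip of width $r$ has mass at most $r$.

\begin{theorem}[Normal Retrieval]\label{thm:list}
Let $0<\delta\le\min\{c_0,1/k\}$ for a small absolute constant $c_0$, let $\delta<\gamma(K)$, and put $L=\log(1/\delta)$. Algorithm \ref{alg:list} uses only training examples and runs in time $\poly(d/\delta)\,k^{O(\min\{k,L\})}$. With probability at least $0.99$ it outputs a list $\List$ of unit vectors such that
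\[
\min_{w\in\List}\|w-w_i\|\le \frac{2\,r_i(\delta)}{\sqrt L}\qquad\text{for every } i\in[k].
\]
\end{theorem}

The proof is in Appendix \ref{app:list}. The list also contains spurious vectors. In Appendix \ref{app:proper} we select the genuine ones and obtain the following.

\begin{theorem}[Facet Retrieval]\label{thm:proper}
Let $0<\xi\le\min\{\gamma(K),1/2\}$. There is an algorithm that uses only training examples, runs in time $\poly(d/\xi)\,k^{O(\min\{k,\log(k/\xi)\})}$, and with probability at least $0.98$ outputs an intersection $\Khat$ of at most $k$ halfspaces $\{\hat w_j\cdot x\le\hat t_j\}$, with $\|\hat w_j\|=1$, such that
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item for each $j$ there is an $i$ with $\|\hat w_j-w_i\|+|\hat t_j-t_i|\le\xi$, and
\item $\gamma(\Khat\triangle K)\le\xi$.
\end{enumerate}
For the homogeneous class, we may require $\hat t_j=0$.
\end{theorem}

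\begin{corollary}[PAC Learning]\label{cor:pac}
Intersections of $k$ general halfspaces are properly PAC learnable under $\gamma$ to error $\eps$ in time $\poly(d)(k/\eps)^{O(\log k)}$, with no balance assumption.
\end{corollary}
\begin{proof}
Estimate $\gamma(K)$ within $\eps/4$. If the estimate is below $3\eps/4$, output the empty set. Otherwise apply Theorem \ref{thm:proper} with $\xi=\eps/2$.
\end{proof}

\subsection{Intersections of Homogeneous Halfspaces}

Both of our learners are instances of Algorithm \ref{alg:tds}. There, $H(x)$ is the vector of the $N=\binom{d+p}{p}$ orthonormal Hermite polynomials of degree at most $p$.

\begin{algorithm}[ht]
\caption{Proper TDS Learner for Halfspace Intersections}\label{alg:tds}
\KwIn{Training and test examples, parameters $\eps$, $p$, $\delta$}
Set $\alpha=\eps/(25k)$, $T=\sqrt p\,\alpha^{-1/(2p)}$, $\xi=\alpha/(2T)$ and $G=\{x:\|H(x)\|^2\le N/\alpha\}$.\\
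Obtain $\List$ from Theorem \ref{thm:list} and $\Khat$ from Theorem \ref{thm:proper}.\\
Using Gaussian samples, find for each $w\in\List$ a number $s(w)$ with $\gamma(\Khat\cap\{w\cdot x>s(w)\})\in[4\alpha,6\alpha]$.\\
Below, estimate probabilities within $\alpha$ and matrix entries within $1/N$.\\
\textbf{Reject} if the estimate of $\D'(\R^d\setminus G)$ exceeds $2\alpha$, or if the estimate of $\E_{\D'}[HH^\top\ind_G]$ has operator norm above $2$.\\
\textbf{Reject} if, for some $j$, the estimate of $\D'(|\hat w_j\cdot x-\hat t_j|\le\alpha)$ exceeds $2\alpha$.\\
\textbf{Reject} if, for some $w\in\List$, the estimate of $\D'(\Khat\cap\{w\cdot x>s(w)\})$ exceeds $7\alpha$.\\
\textbf{Otherwise,} accept and output $\Khat$.
\end{algorithm}

\begin{proposition}[Correctness of the Tester]\label{prop:tester}
Suppose that $\gamma(K)\ge\eps$, that $\delta\le c_0\alpha$, and that
\begin{equation}\label{eq:star}
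\frac{2\,r_i(\delta)}{\sqrt{\log(1/\delta)}}\le\frac{r_i(\alpha)}{2T}\qquad\text{for every } i\in[k].
\end{equation}
Then Algorithm \ref{alg:tds} is sound and complete. It needs only $N^2+k+|\List|+1$ statistical queries to $\D'$, of tolerance $\alpha/N^2$.
\end{proposition}

The proof is in Appendix \ref{app:tester}. It remains to choose $\delta$. In the homogeneous case, the caps of different depths are dilates of one another, so a polynomially small $\delta$ suffices for fixed $k$.

\begin{theorem}[Homogeneous Halfspaces]\label{thm:hom}
For every integer $1\le p\le k$, the class of $\eps$-balanced intersections of $k$ homogeneous halfspaces has a proper TDS learner with running time $d^{O(p)}k^{O(k)}(1/\eps)^{O(k/p)}$. It uses $d^{O(p)}\poly(k/\eps)$ test examples.
\end{theorem}

\subsection{Intersections of General Halfspaces}

For general halfspaces we satisfy \eqref{eq:star} by making $\sqrt{\log(1/\delta)}$ larger than $4T$.

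\begin{theorem}[General Halfspaces]\label{thm:gen}
For every integer $p\ge1$, the class of $\eps$-balanced intersections of $k$ general halfspaces has a proper TDS learner with running time $d^{O(p)}k^{O(p(k/\eps)^{1/p})}$. It uses $d^{O(p)}\poly(k/\eps)$ test examples. In particular, time $(dk)^{O(\log(k/\eps))}$ suffices.
\end{theorem}

To compare with the lower bound, put $\ell=\log(k/\eps)$ and
\[
\qg=\frac{\ell}{\log\log d},\qquad \qh=\min\Bigl\{\qg,\sqrt{\frac{k\ell}{\log d}}\Bigr\}.
\]

\begin{corollary}\label{cor:opt}
If $k/\eps\le d$ and $\log k\le(\log d)^{0.99}$, then $\eps$-balanced intersections can be TDS learned in time $d^{O(1+\qg)}$, and homogeneous ones in time $d^{O(1+\qh)}$. The inverse tolerance of the queries to $\D'$ obeys the same bounds.
\end{corollary}

Theorems \ref{thm:hom} and \ref{thm:gen} and Corollary \ref{cor:opt} are proved in Appendix \ref{app:params}.

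\section{Statistical Query Lower Bounds}

We use the same model as \cite{KSV24a}. The learner may process its training examples arbitrarily, and it reaches the test distribution only through statistical queries \cite{Kea98}.

\begin{definition}[Statistical Query]
A query of tolerance $\tau$ is a function $f:\R^d\to[-1,1]$. It may be answered by any number within $\tau$ of $\E_{\D'}f$. Queries may depend on the training examples and on earlier answers.
\end{definition}

\begin{theorem}[SQ Lower Bound]\label{thm:lower}
There are absolute constants $c,C>0$ with the following property. Let $k\ge3$, $\eps\le1/100$ and $k/\eps\le d$. Let $q=\qg$ for general halfspaces and $q=\qh$ for homogeneous halfspaces, and suppose that $q\ge C$. Then no TDS learner for $\frac13$-balanced intersections of $k$ such halfspaces uses at most $d^{cq}$ training examples and at most $d^{cq}$ queries, all of tolerance at least $d^{-cq}$.
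\end{theorem}

The proof is in Appendix \ref{app:lower}. We start from a known target $K_0$ and add $\lfloor k/3\rfloor$ randomly oriented halfspaces that are unlikely to change any training label. The test distribution violates each of them with probability $\Theta(\eps/k)$, yet it matches $\Theta(q)$ moments of the Gaussian. The learner cannot distinguish this instance from $K_0$ with no shift, on which it must accept.

\begin{remark}
Take $\eps=1/100$ and $k=\lfloor d/100\rfloor$. The bound becomes $d^{\Omega(\log d/\log\log d)}$ for homogeneous halfspaces. So no SQ learner runs in time $\poly(d,k,1/\eps)$, even at constant accuracy and balance.
\end{remark}

\appendix

\section{Additional Tools}

We use without comment the bounds $\Phi(-s)\le\frac12e^{-s^2/2}$ for $s\ge0$ and $\|a/\|a\|-b/\|b\|\|\le2\|a-b\|/\|b\|$ for nonzero vectors. For $f=\sum_a\hat f(a)H_a$ in the orthonormal Hermite basis, $\|\nabla f\|_2^2=\sum_a|a|\hat f(a)^2$. The smoothing operator
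\[
(\mathsf Sf)(x)=\E_{z\sim\gamma}\,f\bigl((x+z)/\sqrt2\bigr)
\]
multiplies $\hat f(a)$ by $2^{-|a|/2}$. For a subspace $U$, let $\E_Uf$ be the conditional expectation of $f$ given the projection of $x$ onto $U$.

\begin{fact}\label{fact}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\cite{Pre73}} Marginals of log-concave functions are log-concave.
\item \textnormal{\cite{BL76}} If $\mu$ is $\gamma$ conditioned on a convex set, then $\var_\mu\psi\le\E_\mu\|\nabla\psi\|^2$ for every polynomial $\psi$.
\item \textnormal{\cite{Bor74}} A real random variable $X$ with log-concave density satisfies $\E X^2\le C(\E|X|)^2$.
\item \textnormal{\cite{KOS08}} If $K$ is an intersection of $k$ halfspaces, the Hermite coefficients of $\ind_K$ of degree above $D$ have squares summing to $O(k/\sqrt D)$.
\item \textnormal{(VC theory)} Fix a set $K$ and an $m$-dimensional subspace. With probability $0.999$, a sample of size $O(m/\nu^2)$ estimates $\gamma(K\cap H)$ within $\nu$ simultaneously for all open or closed halfspaces $H$ with normal in the subspace.
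\end{enumerate}
\end{fact}

The next lemma is the source of the quasi-polynomial bound. It needs no convexity.

\begin{lemma}[Random Gradients]\label{lem:grad}
There is an absolute constant $C_1\ge1$ with the following property. Let $L\ge1$ and let $u$ be a unit vector. Suppose that $f:\R^d\to[0,1]$ has $\E f\ge e^{-2L}$ and vanishes on $\{u\cdot x>3\sqrt L\}$, and put $F=\mathsf Sf$. Then with probability at least $e^{-C_1L}$ over $x\sim\gamma$,
\[
\|\nabla F(x)\|\ge e^{-C_1L}\qquad\text{and}\qquad\Bigl\|u+\frac{\nabla F(x)}{\|\nabla F(x)\|}\Bigr\|\le\frac1{50}.
\]
\end{lemma}
\begin{proof}
The function $F$ is smooth with values in $(0,1)$. Put $h=\Phi^{-1}(F)$. For a unit vector $v$ we have $v\cdot\nabla F(x)=\E_z[(v\cdot z)f((x+z)/\sqrt2)]$. Among $[0,1]$-valued functions of $z$ with mean $F(x)$, the correlation with $v\cdot z$ is largest for the indicator of $\{v\cdot z\ge-h(x)\}$, where it equals $\phi(h(x))$. As $\nabla F=\phi(h)\nabla h$, this gives $\|\nabla h\|\le1$. The support condition gives $F(x)\le\Phi(3\sqrt{2L}-u\cdot x)$, so
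\begin{equation}\label{eq:h}
h(x)\le5\sqrt L-u\cdot x .
\end{equation}

Let $G=\{x:F(x)\ge e^{-2L}/2,\ |u\cdot x|\le3\sqrt L\}$. Since $\E F=\E f$, we have $\gamma(G)\ge e^{-2L}/2-e^{-9L/2}\ge e^{-2L}/4$. On $G$ we have $-2\sqrt L\le h\le8\sqrt L$. Put $\kappa=1/5000$ and $\lambda=20\sqrt L/\kappa$. For $x\in G$, \eqref{eq:h} gives
\[
\int_0^\lambda\bigl(1+\partial_uh(x+su)\bigr)\,ds=\lambda+h(x+\lambda u)-h(x)\le10\sqrt L=\frac{\kappa\lambda}{2}.
\]
The integrand is nonnegative, so it is at most $\kappa$ on at least half of $[0,\lambda]$. By Fubini's theorem there are $s\in[0,\lambda]$ and $G'\subseteq G$ with $\gamma(G')\ge\gamma(G)/2$ such that $\partial_uh\le-(1-\kappa)$ on $G'+su$. Comparing densities,
\[
\gamma(G'+su)\ge e^{-3\lambda\sqrt L-\lambda^2/2}\gamma(G')\ge e^{-O(L)} .
\]
On $G'+su$ we have $1-\kappa\le\|\nabla h\|\le1$ and $|h|\le8\sqrt L+\lambda$. Hence $\|\nabla F\|\ge e^{-O(L)}$ there. Moreover, the unit vector $-\nabla F/\|\nabla F\|$ has inner product at least $1-\kappa$ with $u$, so it is within $\sqrt{2\kappa}=1/50$ of $u$.
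\end{proof}

The second lemma says that a convex set has few thin caps that are both heavy and well separated in direction.

\begin{lemma}[Packing Thin Caps]\label{lem:pack}
There is an absolute constant $C_2$ with the following property. Let $h>0$ and $\beta\in(0,1)$. Let $v_1,\dots,v_n\in\R^m$ be unit vectors at pairwise distance at least $C_2(m+\log(1/\beta))h$, and let $Q=\bigcap_j\{v_j\cdot x\le s_j\}$. If every cap $Q_j=Q\cap\{v_j\cdot x\ge s_j-h\}$ has $\gamma(Q_j)\ge\beta$, then $n\le4\beta^{-3}$.
\end{lemma}
\begin{proof}
Let $\mu_j$ be $\gamma$ conditioned on $Q_j$. Denote its mean by $c_j$, its covariance by $\Sigma_j$, and the eigenvalues of $\Sigma_j$ by $\sigma_1^2,\dots,\sigma_m^2$. A Gaussian maximizes entropy for a given covariance, so
\[
\log\frac1\beta\ge\mathrm{KL}(\mu_j\|\gamma)\ge\frac{\|c_j\|^2}2+\sum_{l=1}^m\Bigl(\frac{\sigma_l^2-1}2+\log\frac1{\sigma_l}\Bigr).
\]
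Each summand is nonnegative, and it is at least $\frac12\log(1/\sigma_l)$ for $l\in I:=\{l:\sigma_l\le1/4\}$. Thus
\begin{equation}\label{eq:kl}
\|c_j\|^2\le2\log(1/\beta)\qquad\text{and}\qquad\prod_{l\in I}\sigma_l^{-1}\le\beta^{-2}.
\end{equation}

Put $\lambda=1/(2m+2\log(1/\beta))$ and $Q_j'=(1-\lambda)Q_j+\lambda c_j\subseteq Q_j$. Since $\|(1-\lambda)y+\lambda c_j\|^2\le\|y\|^2+\lambda\|c_j\|^2$, a change of variables gives
\[
\gamma(Q_j')\ge(1-\lambda)^me^{-\lambda\|c_j\|^2/2}\gamma(Q_j)\ge\beta/4 .
\]
It therefore suffices to show that no point lies in more than $\beta^{-2}$ of the sets $Q'_j$.

Fix $j$ and $x\in Q'_j$. Suppose that $x\in Q_{j'}$, and put $v=v_{j'}-v_j$. For $y\in Q_j$ we have $v\cdot y\le s_{j'}-s_j+h$, while $v\cdot x\ge s_{j'}-s_j-h$. So $v\cdot(y-x)\le2h$ on $Q_j$. By convexity, $x+\lambda(y-c_j)\in Q_j$ whenever $y\in Q_j$. Hence $v\cdot(y-c_j)\le2h/\lambda$ on $Q_j$. Under $\mu_j$ this variable has mean zero, so its absolute value has mean at most $4h/\lambda$. By Fact \ref{fact}(i) and (iii), $v^\top\Sigma_jv\le b^2$ for some $b=O(h/\lambda)$.

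Choose $C_2$ so that the vectors $v$ arising from different $j'$ are at least $10b$ apart, and write them in the eigenbasis of $\Sigma_j$. Their parts outside $I$ have norm at most $4b$, so their parts in $I$ are at least $6b$ apart. These parts lie in the ellipsoid with semiaxes $b/\sigma_l\ge4b$, $l\in I$. The open balls of radius $3b$ around them are disjoint and lie in twice this ellipsoid. By volume and \eqref{eq:kl}, there are at most $\prod_{l\in I}2/(3\sigma_l)\le\beta^{-2}$ of them. (If $I$ is empty, there is only one.)
\end{proof}

\section{Approximate Retrieval of the Subspace and the Normals}\label{app:list}

\subsection{Subspace Retrieval through PCA}

\begin{lemma}[cf.\ \cite{Vem10b,DKS18}]\label{lem:pca}
Let $0<\zeta\le\gamma(K)$. In time $\poly(dk/\zeta)$ we can find a subspace $U$ with $1\le\dim U\le k+1$ such that, with probability at least $0.999$, $\|\ind_K-\E_U\ind_K\|_2\le\zeta$.
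\end{lemma}
\begin{proof}
We may assume $d>k+1$. Let $f$ be the part of $\ind_K$ of Hermite degree at most $D$. By Fact \ref{fact}(iv), some $D=O(k^2/\zeta^4)$ gives $\|\ind_K-f\|_2\le\zeta/2$. This polynomial is used only in the analysis. Put $\beta=\zeta^2/(36dD)$.

Let $\mu$ be $\gamma$ conditioned on $K$, with mean $a$ and covariance $\Sigma$. Its density is at most $1/\zeta$ times that of $\gamma$. By Chebyshev's inequality, $\poly(d/(\beta\zeta))$ examples give estimates with $\|\hat a-a\|\le\beta$ and $\|\widehat\Sigma-\Sigma\|\le\beta$. Let $U$ be spanned by $\hat a$ and the $k$ bottom eigenvectors of $\widehat\Sigma$. The matrix $\Sigma$ is the identity on $W^\perp$, so at most $k$ of its eigenvalues are below $1$. Hence every unit vector $v\perp U$ has $|a\cdot v|\le\beta$ and $v^\top\Sigma v\ge1-2\beta$.

By Fact \ref{fact}(ii), the bilinear form $\E_\mu[\nabla\psi\cdot\nabla\psi']-\cov_\mu(\psi,\psi')$ is positive semidefinite. Its value at $\psi=\psi'=v\cdot x$ is at most $2\beta$. The Cauchy--Schwarz inequality for this form gives, for every polynomial $\psi$,
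\[
\bigl|\E_\mu[(v\cdot x)\psi-\partial_v\psi]\bigr|\le\sqrt{2\beta}\,\|\nabla\psi\|_{L^2(\mu)}+\beta\|\psi\|_{L^2(\mu)} .
\]
Multiplying by $\gamma(K)$, we get
\[
\bigl|\E[\ind_K\cdot((v\cdot x)\psi-\partial_v\psi)]\bigr|\le\sqrt{2\beta}\,\|\nabla\psi\|_2+\beta\|\psi\|_2 .
\]
Take $\psi=\partial_vf$. The polynomial $(v\cdot x)\psi-\partial_v\psi$ has degree at most $D$, so we may replace $\ind_K$ by $f$ on the left. Gaussian integration by parts then shows that the left side equals $\|\psi\|_2^2$. Since $\|\nabla\psi\|_2\le\sqrt D\|\psi\|_2$, we conclude that $\|\partial_vf\|_2\le3\sqrt{\beta D}$.

The Gaussian Poincar\'e inequality on $U^\perp$ now gives $\|f-\E_Uf\|_2\le3\sqrt{d\beta D}=\zeta/2$. As $\mathrm{Id}-\E_U$ is a contraction, the lemma follows.
\end{proof}

\subsection{Refining and Pruning Candidates}

Fix $\delta$ and $L$ as in Theorem \ref{thm:list}, and write $r_i=r_i(\delta)$. Put $\nu=10^{-5}e^{-3C_1L}$. Let $U$ be given by Lemma \ref{lem:pca} with $\zeta=\sqrt\nu$, and let $m=\dim U$.

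Draw a fresh training sample $S$ of size $\Theta(k\delta^{-12})$. For a unit vector $w\in U$, consider the values $w\cdot x$ over the positive examples in $S$. Let $\bar\theta(w)$ be the largest of them and $\theta(w)$ the $\lceil\delta|S|/4\rceil$-th largest. With probability at least $0.998$, Fact \ref{fact}(v) holds for $S$ with error $\delta^6$, and every point of $S$ projects onto $U+W$ with norm at most $M:=C\sqrt{k+L}$. We take $M\ge\sqrt{2L}$, and we condition on these events and on the success of Lemma \ref{lem:pca}. Then, for all unit $w\in U$ and all $i$,
\begin{gather}
\delta/8\le\gamma(K\cap\{w\cdot x\ge\theta(w)\})\le\delta/3,\qquad
\gamma(K\cap\{w\cdot x>\bar\theta(w)\})\le\delta^6,\label{eq:quant}\\
\bar\theta(w)\le t_i+M\|w-w_i\|,\qquad
\theta(w)\ge t_i-r_i-\sqrt{2L}\,\|w-w_i\|.\label{eq:theta}
\end{gather}
Only the last inequality needs an argument. Let $t$ be its right side. The set $K\cap\{w\cdot x\ge t\}$ contains all points of $\capp_i(r_i)$ with $(w_i-w)\cdot x\le\sqrt{2L}\|w-w_i\|$. Its mass is therefore at least $\delta-\delta/2>\delta/3$, and \eqref{eq:quant} forces $\theta(w)\ge t$.

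\begin{lemma}[Refinement]\label{lem:refine}
There is a procedure $\textsc{Refine}(w,\rho)$, for unit $w\in U$ and $0<\rho\le2$, that runs in time $\poly(d/\delta)k^{O(\min\{k,L\})}$. It returns at most $e^{O(\min\{k,L\})}$ unit vectors of $U$, one of which is $w$. For each $i$ with $\|w-w_i\|\le\rho$ and $r_i\le\rho\sqrt L/2$, with probability at least $1-\delta^3$, one of them is within $\rho/2$ of $w_i$.
\end{lemma}
\begin{proof}
Let $f=\ind_K\cdot\ind\{w\cdot x\ge\theta(w)\}$ and $F=\mathsf Sf$. We can evaluate $f$ on training examples. Choose an integer $D=O(L)$, $D\ge2$, with $D2^{-D}\le\nu$. Work in an orthonormal basis that extends a basis of $U$, and let $N_D=\binom{m+D}D$. The procedure has three steps.
\begin{enumerate}
\item From $\lceil2N_D/(\nu\delta^3)\rceil$ fresh examples, compute empirical estimates $\tilde f(a)$ of the $N_D$ Hermite coefficients of $f$ that have degree at most $D$ and involve only coordinates in $U$. Put $P=\sum_a2^{-|a|/2}\tilde f(a)H_a$.
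\item At $\lceil8Le^{C_1L}\rceil$ fresh Gaussian points, compute $-\nabla P/\|\nabla P\|\in U$, skipping zero gradients. Keep a maximal $\frac1{25}$-separated subset $V$ of these vectors.
\item Return $w$ and the normalizations of the nonzero vectors $w+s\hat u$, for $\hat u\in V$ and $s\in\{5\rho/8,7\rho/8\}$.
\end{enumerate}
We have $|V|\le\min\{e^{O(L)},51^m\}$ and $N_D\le\min\{2^{m+D},(m+1)^D\}$. This gives the bounds on size and time.

Fix $i$ as in the statement and put $\Delta=\|w-w_i\|$. If $\Delta\le\rho/2$, then $w$ itself works. Otherwise $r_i\le\Delta\sqrt L$. Let $u=(w_i-w)/\Delta$. Wherever $f(x)=1$, \eqref{eq:theta} gives
\[
u\cdot x\le\frac{t_i-\theta(w)}\Delta\le\sqrt L+\sqrt{2L}\le3\sqrt L .
\]
Also $\E f\ge\delta/8\ge e^{-2L}$. So Lemma \ref{lem:grad} applies to $f$ and $u$.

Each estimate $\tilde f(a)$ averages a variable of variance at most $1$. By Markov's inequality, the squared estimation errors sum to at most $\nu$, except with probability $\delta^3/2$. Since $w\in U$, we have $\|f-\E_Uf\|_2\le\|\ind_K-\E_U\ind_K\|_2\le\sqrt\nu$. Now $j2^{-j}\le1$ for all $j$, and $j2^{-j}\le\nu$ for $j>D$. Splitting the Hermite expansion into estimated coefficients, coefficients involving $U^\perp$, and the remaining ones of high degree, we get
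\[
\|\nabla F-\nabla P\|_2^2\le3\nu .
\]
Hence $\|\nabla F(x)-\nabla P(x)\|\le e^{-C_1L}/100$ outside a set of mass $0.3e^{-C_1L}$. With Lemma \ref{lem:grad}, each point in step 2 yields a vector within $1/25$ of $u$ with probability at least $e^{-C_1L}/2$. All points fail with probability at most $e^{-4L}\le\delta^3/2$.

If some point succeeds, then some $\hat u\in V$ has $\|\hat u-u\|\le2/25$. One of the two step sizes has $|s-\Delta|\le\rho/8$. As $w_i=w+\Delta u$, we obtain $\|w+s\hat u-w_i\|\le\rho/8+2\rho/25<\rho/4$. Normalization at most doubles this distance.
\end{proof}

Put $R=3MC_2(m+\log(16/\delta))$, so that $R=\poly(kL)$. For a finite set $\A$ of unit vectors in $U$, the procedure $\textsc{Prune}(\A,\sigma)$ discards every $w$ with $\bar\theta(w)-\theta(w)>3M\sigma$. It returns a maximal $R\sigma$-separated subset of the rest.

\begin{lemma}[Pruning]\label{lem:prune}
$\textsc{Prune}(\A,\sigma)$ returns $O(\delta^{-3})$ vectors. If $r_i\le\sigma\sqrt L$ and $\A$ has a vector within $\sigma$ of $w_i$, then the output has a vector within $(R+1)\sigma$ of $w_i$.
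\end{lemma}
\begin{proof}
If $r_i\le\sigma\sqrt L$ and $\|w-w_i\|\le\sigma$, then \eqref{eq:theta} gives $\bar\theta(w)-\theta(w)\le M\sigma+\sigma\sqrt L+\sigma\sqrt{2L}\le3M\sigma$. So $w$ is not discarded, and maximality gives the second claim.

Suppose that the output contains vectors $v_1,\dots,v_n$ with $n=\lfloor4(16/\delta)^3\rfloor+1$. Define $Q$ and $Q_j$ as in Lemma \ref{lem:pack}, with $s_j=\bar\theta(v_j)$ and $h=3M\sigma$. These sets depend only on the projection onto $U$. By \eqref{eq:quant}, $\gamma(K\setminus Q)\le n\delta^6\le\delta/16$ when $c_0$ is small. The cap $Q_j$ contains $Q\cap K\cap\{v_j\cdot x\ge\theta(v_j)\}$, so $\gamma(Q_j)\ge\delta/16$. This contradicts Lemma \ref{lem:pack} with $\beta=\delta/16$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:list}}

\begin{algorithm}[ht]
\caption{Normal Retrieval}\label{alg:list}
\KwIn{Training examples, parameters $k$, $\delta$}
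Compute $U$ and draw $S$. Set $J=\lceil\log_2(2R+2)\rceil$, $\rho=2$ and $\List=\emptyset$.\\
Let $\A_0$ consist of one arbitrary unit vector of $U$.\\
\While{$\rho\ge\delta/\sqrt L$}{
 \For{$j=1,\dots,J$}{$\A_j\leftarrow\bigcup_{w\in\A_{j-1}}\textsc{Refine}(w,2^{1-j}\rho)$}
 $\List\leftarrow\List\cup\A_J$, \quad $\A_0\leftarrow\textsc{Prune}(\A_J,2^{-J}\rho)$, \quad $\rho\leftarrow\rho/2$
}
\textbf{Output} $\List$.
\end{algorithm}

\paragraph{Correctness.}
Call an iteration of the outer loop a phase. Fix $i$ and put $\rho_i=2r_i/\sqrt L$. Say that $i$ is \emph{done} once some $\A_j$ computed or used in a phase has a vector within $\rho_i$ of $w_i$. That vector enters $\List$, because $\A_0\subseteq\dots\subseteq\A_J$. We claim that at the start of each phase, either $i$ is done or $\A_0$ has a vector within $\rho$ of $w_i$. This is clear when $\rho=2$.

Suppose that $i$ is not done and that $\A_{j-1}$ has a vector within $\sigma=2^{1-j}\rho$ of $w_i$. Then $\sigma>\rho_i$, that is, $r_i<\sigma\sqrt L/2$. By Lemma \ref{lem:refine}, except with probability $\delta^3$, the set $\A_j$ has a vector within $\sigma/2$ of $w_i$. If $i$ is still not done after $J$ steps, then $2^{-J}\rho>\rho_i$. Lemma \ref{lem:prune} then leaves a vector within $(R+1)2^{-J}\rho\le\rho/2$ of $w_i$. This proves the claim.

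The last phase starts with $\rho<2\delta/\sqrt L\le\rho_i$, so $i$ is done by the end. There are $O(L)$ phases, and $J=O(\log(kL))=O(L)$. For each $i$ we thus rely on $O(L^2)$ calls to \textsc{Refine}, each with fresh randomness. The total failure probability is at most $0.003+O(kL^2\delta^3)\le0.01$.

\paragraph{Running Time.}
Each phase starts with $O(\delta^{-3})$ vectors; we abort if this bound fails. During the phase, their number grows by a factor of at most $\exp(O(\min\{k,L\}\log(kL)))$. For $L\le k$ this is $k^{O(L)}$. For $L>k$ it is $k^{O(k)}(L/k)^{O(k)}\le k^{O(k)}e^{O(L)}$. Together with Lemma \ref{lem:refine}, this gives the stated time. \qed

\section{TDS Learning Intersections of Halfspaces}

\subsection{Selecting the Facets: Proof of Theorem \ref{thm:proper}}\label{app:proper}

For a small constant $c$, put
\[
\tau=(c\xi/k)^4,\qquad\sigma=\tau^3,\qquad h=10\sigma,\qquad\beta=\tau^4,\qquad L=\log(1/\beta).
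\]
The distance between pairs $(w,t)$ and $(w',t')$ is $\|w-w'\|+|t-t'|$. Call $i$ \emph{visible} if $\gamma(\capp_i(\sigma))\ge\beta$.

Run Theorem \ref{thm:list} with $\delta=\beta$. For each $w\in\List$ and each $t\in\sigma\mathbb Z\cap[-L,L]$, consider
\[
B(w,t)=K\cap\{t-h\le w\cdot x\le t\}\qquad\text{and}\qquad X(w,t)=K\cap\{w\cdot x>t\}.
\]
Estimate the masses of all these sets within $\beta/100$, using Fact \ref{fact}(v). \emph{Approve} $(w,t)$ if the first estimate is at least $0.9\beta$ and the second is at most $0.1\beta$. The running time is as stated.

\paragraph{Visible Facets Are Approved.}
Let $i$ be visible. Then $r_i(\beta)\le\sigma$, so some $w\in\List$ has $\|w-w_i\|\le2\sigma/\sqrt L$. Hence $|(w-w_i)\cdot x|\le4\sigma$ outside a set of mass $\beta^2$. Visibility also gives $|t_i|\le\sqrt{2L}+\sigma$, so the grid contains a point $t\in[t_i+4\sigma,t_i+5\sigma]$. For this pair, $\gamma(X(w,t))\le\beta^2$ and $\gamma(B(w,t))\ge\beta-\beta^2$. It is therefore approved, and it is within $\tau$ of $(w_i,t_i)$.

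\paragraph{Approved Pairs Are Close to True Pairs.}
Let $(w,t)$ be approved. Translating $B(w,t)$ by $hw$ multiplies the density by at least $e^{-hL-h^2/2}\ge1/2$. The translate thus has mass at least $0.44\beta$. It lies in $\{t\le w\cdot y\le t+h\}$, so its part inside $K$ has mass at most $0.11\beta$. Hence, for some $i$, it has a subset $Y$ of mass at least $\beta/(4k)$ on which $w_i\cdot y>t_i$.

For $y\in Y$ we have $y-hw\in K$. This shows that $w_i\cdot w>0$ and $t_i<w_i\cdot y\le t_i+h$. So $Y$ lies in two strips of width $h$ whose normals form an angle $\omega<\pi/2$. If $\omega>0$, their intersection has mass at most $h^2/(2\pi\sin\omega)$. In all cases,
\[
\|w-w_i\|\le\sqrt2\sin\omega\le kh^2/\beta=100k\tau^2 .
\]
Since $\gamma(Y)>\beta^2$, some $y\in Y$ has $|(w-w_i)\cdot y|\le2\sqrt L\|w-w_i\|$. Therefore $|t-t_i|\le h+200k\tau^2\sqrt L$. For small $c$, the pair $(w,t)$ is within $\tau$ of $(w_i,t_i)$.

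\paragraph{The Hypothesis.}
In the homogeneous case, first replace every approved threshold by $0$, which preserves the two closeness statements above. Choose a maximal set of approved pairs at pairwise distance greater than $2\tau$, and let $\Khat$ be the intersection of their halfspaces. Each chosen pair is within $\tau$ of a true pair, which gives (a). No two are within $\tau$ of the same true pair, so at most $k$ are chosen. Every visible pair is within $3\tau$ of a chosen one.

Suppose that two pairs at distance at most $3\tau$ disagree on $x$. Then $|w\cdot x-t|\le\sqrt\tau$ or $|(w-w')\cdot x-(t-t')|>\sqrt\tau$. By Chebyshev's inequality, this has probability $O(\sqrt\tau)$. Writing $K_{\rm vis}$ for the intersection of the visible halfspaces, we get
\[
\gamma(K\setminus\Khat)+\gamma(\Khat\setminus K_{\rm vis})=O(k\sqrt\tau).
\]

It remains to bound $\gamma(K_{\rm vis}\setminus K)$, and here we use $\gamma(K)\ge\xi$. Let $\psi(s)$ be the mass of the set obtained from $K$ by adding $s$ to every invisible threshold. By Fact \ref{fact}(i), $\psi$ is log-concave. By the definition of visibility,
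\[
\psi(-\sigma)\ge\psi(0)-k\beta\ge\psi(0)e^{-2k\beta/\xi}.
\]
Log-concavity gives $\psi(s)\le\psi(0)e^{2k\tau s/\xi}$ for $s\ge0$. Take $s=\tau^{-1/2}$. Then $\psi(s)-\psi(0)\le4k\sqrt\tau/\xi$. Also $t_i\ge-\sqrt{2\log(1/\xi)}\ge-s/2$, so each relaxed constraint fails with probability at most $4\tau$. Hence $\gamma(K_{\rm vis}\setminus K)\le4k\sqrt\tau/\xi+4k\tau$. Altogether $\gamma(\Khat\triangle K)=O(k\sqrt\tau/\xi)\le\xi$, which is (b). \qed

\subsection{The Tester: Proof of Proposition \ref{prop:tester}}\label{app:tester}

Assume that Theorems \ref{thm:list} and \ref{thm:proper} succeed. Then $\gamma(\Khat)\ge\eps-\xi>6\alpha$, so the numbers $s(w)$ exist. By Fact \ref{fact}(v), empirical quantiles of $\poly(d/\alpha)$ Gaussian points provide them with probability $0.99$. The functions $\frac\alpha NH_aH_b\ind_G$ take values in $[-1,1]$, so every estimate for $\D'$ is a statistical query of tolerance $\alpha/N^2$. By Hoeffding's inequality, $O(N^4\alpha^{-2}\log(Nk|\List|))$ test examples answer all of them with probability $0.99$. The total failure probability is at most $0.05$. Note that the matrix is estimated within $1$ in operator norm.

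\paragraph{Completeness.}
Let $\D'=\gamma$. Markov's inequality gives $\gamma(\R^d\setminus G)\le\alpha$, and $\E[HH^\top\ind_G]\preceq I$. Each tested strip has mass at most $\alpha$, and each set in the last test has mass at most $6\alpha$. So all tests pass.

\paragraph{Soundness.}
Suppose that all tests pass. For a unit vector $u$, write $(u\cdot x)^p=a\cdot H(x)$. Then $\|a\|^2=(2p-1)!!\le p^p=\alpha T^{2p}$. We have $\E_{\D'}[HH^\top\ind_G]\preceq3I$ and $\D'(\R^d\setminus G)\le3\alpha$. By Markov's inequality, for every vector $v$,
\begin{equation}\label{eq:tails}
\gamma(v\cdot x>T\|v\|)\le\alpha\qquad\text{and}\qquad\D'(v\cdot x>T\|v\|)\le6\alpha .
\end{equation}

Consider first $x\in K\setminus\Khat$. Then $\hat w_j\cdot x>\hat t_j$ for some $j$. Take $i$ as in Theorem \ref{thm:proper}(a). Since $w_i\cdot x\le t_i$,
\[
0<\hat w_j\cdot x-\hat t_j\le\xi+(\hat w_j-w_i)\cdot x .
\]
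So either $x$ lies in the $j$-th tested strip, or $(\hat w_j-w_i)\cdot x>\alpha/2\ge T\|\hat w_j-w_i\|$. Therefore $\D'(K\setminus\Khat)\le k(3\alpha+6\alpha)$.

Next we bound $\D'(\Khat\setminus K)$. Fix $i$ and put $r=r_i(\alpha)$. By \eqref{eq:star}, some $w\in\List$ has $T\|w-w_i\|\le r/2$. A point of $\Khat$ with $w\cdot x>t_i-r/2$ lies in $\Khat\setminus K$, or lies in $\capp_i(r)$, or has $(w-w_i)\cdot x>r/2$. Each of these events has Gaussian mass at most $\alpha$. Thus $\gamma(\Khat\cap\{w\cdot x>t_i-r/2\})\le3\alpha$, which forces $s(w)<t_i-r/2$.

Consequently, a point of $\Khat$ with $w_i\cdot x>t_i$ has $w\cdot x>s(w)$ or $(w_i-w)\cdot x>r/2$. By the last test and \eqref{eq:tails}, such points have $\D'$-mass at most $8\alpha+6\alpha$. Summing over $i$ and adding the first bound gives $\D'(\Khat\triangle K)\le23k\alpha\le\eps$. \qed

\subsection{Choosing the Parameters}\label{app:params}

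\begin{proof}[Proof of Theorem \ref{thm:hom}]
For $0<\lambda\le1$, homogeneity gives $\capp_i(\lambda r)=\lambda\capp_i(r)$. These sets depend only on the projection onto $W$, and $\dim W\le k$. Contraction does not decrease the Gaussian density, so $\gamma(\capp_i(\lambda r))\ge\lambda^k\gamma(\capp_i(r))$. That is, $r_i(\lambda^k\alpha)\le\lambda r_i(\alpha)$. With $\lambda=1/(4T)$, we see that $\delta=c_0\alpha(4T)^{-k}$ satisfies \eqref{eq:star}.

As $p\le k$, we have $1/\delta\le k^{O(k)}(1/\eps)^{O(k/p)}$ and $1/\xi\le\poly(k/\eps)$. The bounds follow from Theorems \ref{thm:list} and \ref{thm:proper}, from $N\le(d+1)^p$, and from $\log|\List|\le\poly(k/\eps)\log d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Take $\delta=\min\{c_0\alpha,e^{-16T^2}\}$. Then $r_i(\delta)\le r_i(\alpha)$ and $\sqrt{\log(1/\delta)}\ge4T$, which gives \eqref{eq:star}. We have $T^2\le25p(k/\eps)^{1/p}$ and $\log(k/\eps)\le p(k/\eps)^{1/p}$. So both $\log(1/\delta)$ and $\log(k/\xi)$ are $O(p(k/\eps)^{1/p})$, and the bounds follow as before.
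\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
In Theorem \ref{thm:gen}, take $p=\lceil100\qg\rceil$. Then $(k/\eps)^{1/p}\le(\log d)^{0.01}$, so $k^{p(k/\eps)^{1/p}}\le d^p$. This settles the general case, and the homogeneous case when $\qh=\qg$. (For a proper homogeneous learner, use the last sentence of Theorem \ref{thm:proper}.)

Otherwise let $q=\sqrt{k\ell/\log d}<\qg$, and use Theorem \ref{thm:hom} with $p=\lceil q\rceil\le k$. Then $(k/p)\log(1/\eps)\le k\ell/q=q\log d$. Moreover, $k=q^2\log d/\ell\le q\log d/\log\log d$. As $q\le\qg\le\log d/\log\log d$, we get $\log k=O(\log\log d)$, and so $k\log k=O(q\log d)$. The running time is $d^{O(1+q)}$.
\end{proof}

\section{SQ Lower Bounds for TDS Learning}\label{app:lower}

\subsection{Hiding One Direction}

\begin{lemma}\label{lem:ngca}
Let $d$ be sufficiently large, let $3\le p\le\log d$ be an integer, let $\sqrt p\le T\le d^{1/10}$, and let $0<\alpha\le(24T)^{-p}$. There is a probability density $(1+g)\phi$ on $\R$ that gives mass at least $\alpha/2$ to $(T,\infty)$ and has the following property. For every $n\ge d/2$ and every $f:\R^n\to[-1,1]$, a uniformly random unit vector $v\in\R^n$ satisfies
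\[
\E_v\bigl|\E_{z\sim\gamma}[f(z)g(v\cdot z)]\bigr|\le d^{-p/8}.
\]
\end{lemma}
\begin{proof}
Let $Y$ be Gaussian with mean $T$ and variance $1$. With $P_j$ the Legendre polynomials, put
\[
Q=\sum_{j=0}^p\frac{2j+1}2\,\E[P_j(Y)]\,P_j .
\]
By orthogonality, $\int_{-1}^1QP=\E P(Y)$ for every polynomial $P$ of degree at most $p$. We have $|P_j(y)|\le\max\{1,2|y|\}^j$ and $(\E|Y|^p)^{1/p}\le T+\sqrt p\le2T$. Hence $|\E P_j(Y)|\le(6T)^p$. On $[-1,1]$, where $|P_j|\le1$, this gives
\[
\alpha|Q|\le\alpha\frac{(p+1)^2}2(6T)^p\le\frac15\le\phi .
\]
Put $b=\alpha Q\ind_{[-1,1]}/\phi$ and $g(x)=\alpha e^{Tx-T^2/2}-b(x)$. Then $|b|\le1$, so $g\ge-1$. Also $g$ is orthogonal under $\gamma$ to all polynomials of degree at most $p$. So $(1+g)\phi$ is a probability density, and it gives mass at least $\alpha\pr(Y>T)=\alpha/2$ to $(T,\infty)$.

The Hermite coefficients of $g$ vanish up to degree $p$. In general they equal $\hat g_j=\alpha T^j/\sqrt{j!}-\hat b_j$, where $\sum_j\hat b_j^2\le1$. Write $g_v(z)=g(v\cdot z)$, and let $v'$ be an independent copy of $v$. By Cauchy--Schwarz in $L^2(\gamma\otimes\gamma)$,
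\[
\E_v\langle f,g_v\rangle^2=\bigl\langle f\otimes f,\ \E_v[g_v\otimes g_v]\bigr\rangle\le\bigl(\E_{v,v'}\langle g_v,g_{v'}\rangle^2\bigr)^{1/2}.
\]
Here $\langle g_v,g_{v'}\rangle=\sum_{j>p}\hat g_j^2(v\cdot v')^j$. The moments $\E(v\cdot v')^{2j}$ decrease with $j$ and are at most $(2j-1)!!/n^j\le(j/n)^j$. Use $\hat g_j^2\le2T^{2j}/j!+2\hat b_j^2$, the bound $j^{j/2}\le j!$, and the triangle inequality in $L^2$. This gives
\[
\E_v\langle f,g_v\rangle^2\le2\sum_{j>p}\Bigl(\frac{T^2}{\sqrt n}\Bigr)^j+2\Bigl(\frac pn\Bigr)^{p/2}\le d^{-p/4}
\]
for large $d$, since $T^2/\sqrt n\le\sqrt2\,d^{-0.3}$. Taking square roots completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

\paragraph{Parameters.}
Let $p=\lfloor c_1q\rfloor$ for a small constant $c_1$. We take $C$ large enough that $p\ge200$. Since $q\le\ell\le\log d$, this also makes $\ell$ and $d$ as large as we need. Put
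\[
Z=d^{p/100},\quad\Lambda=2\log Z,\quad m=\lfloor k/3\rfloor\ge k/5,\quad\alpha=100\eps/m,\quad B=8\sqrt{\log(2k)}.
\]
Let $T=\sqrt{2\Lambda}$ in the general case and $T=B\sqrt{2\Lambda}\,e^{\Lambda/m}$ in the homogeneous case. With $c=c_1/200$ we have $d^{cq}\le Z$. So it suffices to rule out learners with at most $Z$ examples, at most $Z$ queries, and tolerance at least $1/Z$.

We check the hypotheses of Lemma \ref{lem:ngca}. Clearly $T\ge\sqrt p$. As $\Lambda\le(\log d)^2$ and $k\le d$, we have $\log(24T)=O(\log\log d)$ in the general case. In the homogeneous case there is an extra term $\Lambda/m\le p\log d/(10k)$. By the definitions of $\qg$ and $\qh$, in both cases
\[
p\log(24T)\le O(c_1\ell)+c_1^2\ell/10\le\ell/2 .
\]
Hence $T\le e^{\ell/(2p)}\le d^{1/10}$ and $\alpha\le500e^{-\ell}\le e^{-\ell/2}\le(24T)^{-p}$. Let $g$ be given by the lemma.

\paragraph{The Targets.}
Write $x=(x_0,y,z)\in\R\times\R^m\times\R^{d-m-1}$. Let $V=(v_1,\dots,v_m)$ be a uniformly random orthonormal system in the last factor. Define
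\[
\begin{array}{lll}
\text{general:}&K_0=\{x_0\ge0\},&K_V=K_0\cap\bigcap_j\{v_j\cdot z\le T\},\\[3pt]
\text{homogeneous:}&K_0=\bigcap_j\{|y_j|\le Bx_0\},&K_V=K_0\cap\bigcap_j\{v_j\cdot z\le Tx_0\}.
\end{array}
\]
Each set uses at most $3m\le k$ halfspaces.

In the general case, $\gamma(K_0\setminus K_V)\le me^{-\Lambda}$. In the homogeneous case, put $s=e^{-\Lambda/m}/B$. A point of $K_0$ with $x_0\le s$ has $|y_j|\le e^{-\Lambda/m}$ for all $j$, an event of mass at most $e^{-\Lambda}$. A point of $K_0\setminus K_V$ with $x_0>s$ has $v_j\cdot z>Ts=\sqrt{2\Lambda}$ for some $j$. Thus, in both cases,
\begin{equation}\label{eq:invisible}
\gamma(K_0\setminus K_V)\le(m+1)Z^{-2}\le\frac1{100Z}.
\end{equation}

In both cases, $K_0$ lies in $\{x_0\ge0\}$ and contains $\{x_0\ge1/4,\ \max_j|y_j|\le B/4\}$. The condition on $y$ fails with probability at most $m/(2k)^2\le1/36$. It follows that $0.39\le\gamma(K_0)\le1/2$ and $\gamma(K_0\cap\{x_0\le1\})\ge1/5$. In particular, $K_0$ and $K_V$ are $\frac13$-balanced.

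\paragraph{The Test Distribution.}
Let $\D_V$ have density $\prod_{j=1}^m(1+g(v_j\cdot z))$ with respect to $\gamma$. Under $\D_V$, the pair $(x_0,y)$ is Gaussian, and it is independent of the independent variables $v_j\cdot z$. A point of $K_0$ with $x_0\le1$ and some $v_j\cdot z>T$ is outside $K_V$. Therefore
\begin{equation}\label{eq:mass}
\D_V(K_0\setminus K_V)\ge\tfrac15\bigl(1-(1-\alpha/2)^m\bigr)\ge\tfrac15(1-e^{-50\eps})\ge5\eps .
\end{equation}

Fix a query $f$, and let $\D_j$ be defined like $\D_V$ with only the first $j$ factors. Condition on $v_1,\dots,v_{j-1}$. Average $f$ over $x_0$, $y$ and the coordinates along $v_1,\dots,v_{j-1}$, using their law under $\D_{j-1}$. This leaves a function $\bar f$ with values in $[-1,1]$ on a space of dimension at least $d-2m\ge d/2$, in which $v_j$ is uniform. We have $\E_{\D_j}f-\E_{\D_{j-1}}f=\langle\bar f,g_{v_j}\rangle$. Applying Lemma \ref{lem:ngca} for each $j$ gives
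\begin{equation}\label{eq:hybrid}
\E_V\bigl|\E_{\D_V}f-\E_\gamma f\bigr|\le md^{-p/8}.
\end{equation}

\paragraph{The Contradiction.}
Run the learner with target $K_0$ and test distribution $\gamma$, answering its queries exactly. By completeness and soundness, with probability at least $0.9$ it accepts and outputs a set $\Khat$ with $\gamma(\Khat\triangle K_0)\le\eps$. Append the indicator of $\Khat\triangle K_0$ to its list of queries. This run is independent of $V$. By \eqref{eq:hybrid} and Markov's inequality, the probability that some listed query has $|\E_{\D_V}f-\E_\gamma f|>1/Z$ is at most $(Z+1)Zmd^{-p/8}\le0.01$.

Now run the learner with target $K_V$ and test distribution $\D_V$, using the same training points and the same coins. Answer each query by $\E_\gamma f$ if this is within $1/Z$ of $\E_{\D_V}f$, and exactly otherwise. By \eqref{eq:invisible}, the training labels agree with those of the first run except with probability $0.01$. So with probability at least $0.88$, the two runs coincide, the learner accepts, and $\D_V(\Khat\triangle K_0)\le\eps+1/Z\le2\eps$. In that event, \eqref{eq:mass} gives $\D_V(\Khat\triangle K_V)\ge3\eps$. By averaging, this happens with probability at least $0.88$ for some fixed $V$, which contradicts soundness. \qed

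\end{document}
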